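\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,mathtools}
\usepackage[colorlinks=true]{hyperref}

\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\ev}{ev}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\title[Freiman's $3k-3+b$ conjecture]{Freiman's $3k-3+b$ conjecture holds for all sets of at least eleven integers}
\author{Claude}
\date{Autonomous unpublished manuscript}
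\subjclass[2020]{Primary 11P70; Secondary 11B13, 13D40, 14H50, 14N05}
\keywords{Sumset, Freiman dimension, monomial curve, generic hyperplane section, canonical module, Castelnuovo theory}

\begin{document}

\begin{abstract}
Let $A$ be a set of $k\geq11$ integers with $|A+A|=3k-3+b$, where $0\leq b<k/3-2$. We prove that $A$ lies in an arithmetic progression with at most $2k-1+2b$ terms or in a bi-arithmetic progression with at most $k+b$ terms. This settles a conjecture of Freiman. We cut the monomial curve of $A$ by a generic hyperplane in characteristic two and study a graded piece of the canonical module of the section. If $A$ lies in no short progression, we show that the section lies on a curve of small degree. This forces the Freiman dimension of $A$ to be at least two.
\end{abstract}

\maketitle

\section{Introduction}

Let $A$ be a set of $k$ integers and let $2A=\{a+a':a,a'\in A\}$ be its \emph{sumset}. A map $\psi\colon A\to\QQ$ is a \emph{Freiman homomorphism} if $\psi(a)+\psi(a')$ depends only on $a+a'$. These maps form a vector space, and its dimension minus one is the \emph{Freiman dimension} $\dim A$. Equivalently, $\dim A$ is the largest $r$ such that $A$ is Freiman isomorphic to a subset of $\ZZ^r$ lying in no hyperplane (see \cite{KL00}). A \emph{bi-arithmetic progression} is a union $P_1\cup P_2$ of two arithmetic progressions with the same difference such that $2P_1$, $P_1+P_2$, and $2P_2$ are pairwise disjoint.

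Freiman's $3k-4$ theorem says that if $|2A|\leq3k-4$, then $A$ lies in an arithmetic progression with at most $|2A|-k+1$ terms \cite{F73}. The hypothesis cannot be relaxed, since the union of two distant intervals has $|2A|=3k-3$. Freiman also treated the cases $|2A|=3k-3$ and $|2A|=3k-2$. He proposed the following description of the whole range up to $10k/3$.

\begin{conjecture}[Freiman, see \cite{J05}]\label{conj:freiman}
Let $A$ be a set of $k$ integers, with $k$ sufficiently large. Suppose that $|2A|=3k-3+b$, where $0\leq b<k/3-2$. Then $A$ lies in an arithmetic progression with at most $2k-1+2b$ terms or in a bi-arithmetic progression with at most $k+b$ terms.
\end{conjecture}

Freiman described the sets of dimension two in this range \cite[Theorem~1.17]{F73}, so the difficulty lies in dimension one. Using nonstandard analysis, Jin \cite{J05} proved the conjecture for $b\leq\varepsilon k$ with an unspecified $\varepsilon>0$. Improving a result of Candela, Serra, and Spiegel \cite{CSS20}, Lev and Serra showed that a set of dimension one with $|2A|<(13k-9)/4$ lies in a progression with at most $2\cdot10^5k$ terms \cite[Proposition~1]{LS23}. Qualitative structure theorems are known for doubling below $4$ \cite{EGM14} and slightly above it \cite{JM26}.

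Our first result proves the conjecture.

\begin{maintheorem}\label{thm:A}
Conjecture~\ref{conj:freiman} holds for every $k\geq11$.
\end{maintheorem}

The statement is false for $k=10$ (Example~\ref{ex:ten}). We deduce Theorem~\ref{thm:A} from a bound for sets of dimension one, which is sharp for every $b$ (Example~\ref{ex:sharp}).

\begin{maintheorem}\label{thm:B}
Let $A$ be a set of $k\geq7$ integers with $|2A|=3k-3+b$, where $0\leq b\leq(k-4)/3$. If $\dim A=1$, then $A$ lies in an arithmetic progression with at most $2k-1+2b$ terms.
\end{maintheorem}

The same bound is expected whenever $3k-3\leq|2A|\leq4k-8$, as part of Freiman's conjecture on volumes (see \cite{FS18}). We do not reach that larger range.

Our setting resembles the one that Hibi and Miyashita \cite{HM26} used for $h$-vectors of Ehrhart rings. They reduce a monomial ring and its canonical module modulo linear forms with indeterminate coefficients and compare the two reductions through the duality pairing. In characteristic two, they then remove the generic forms from an identity by differentiating it, a technique that goes back to Papadakis and Petrotou \cite{PP20}. We work with the monomial curve $t\mapsto(t^a)_{a\in A}$. Its coordinate ring usually has no Frobenius splitting. However, generic hyperplane sections are reduced, and on a reduced algebra the differentiation reproves a known inequality of Kneser type. Together with a duality pairing, this inequality leads to a statement in Castelnuovo theory.

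To formulate it, let $K/F$ be a separable field extension of degree $d$, and let $\Gamma$ be the set of $F$-embeddings of $K$ into an algebraic closure $\Omega$ of $F$. We call $K/F$ \emph{symmetric} if every even permutation of $\Gamma$ is induced by an automorphism of $\Omega$ over $F$. An $n$-dimensional $F$-subspace $V\subseteq K$ maps $\Gamma$ to $\PP^{n-1}_\Omega$. The product of two subspaces always means the span of the pairwise products.

\begin{maintheorem}\label{thm:C}
Let $K/F$ be a symmetric extension of degree $d$ in characteristic two, and let $V\subseteq K$ be an $F$-subspace of dimension $n$. Suppose that an integer $g\geq0$ satisfies
\[
 \dim V^2\leq2n-1+g,\qquad d\geq2n+2g+1,\qquad n\geq3g+3.
\]
Then $\Gamma$ lies on an irreducible curve in $\PP^{n-1}_\Omega$ of degree at most $n-1+g$. Every quadric containing $\Gamma$ contains this curve.
\end{maintheorem}

In characteristic zero, a conjecture going back to Eisenbud and Harris \cite{EH82} predicts this conclusion for $n\geq g+4$. We refer to Petrakiev \cite{P08} for its history. The case $g=0$ is Castelnuovo's lemma, the case $g=1$ is due to Fano and to Eisenbud and Harris, and Petrakiev treated $g=2$ and, for $n\geq8$, the case $g=3$. A different link between Freiman's theorems and curves is the $3k-4$ theorem for function fields of Couvreur and Z\'emor \cite{CZ24}. For us the essential point is that the lower bound on $d$ becomes exactly Freiman's bound on the length of $A$.

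Section~\ref{sec:kneser} contains the Kneser inequality and the notation for Theorem~\ref{thm:C}. In Section~\ref{sec:partners} we choose a minimal subspace of the canonical module. In Section~\ref{sec:arcs} we use it to construct formal arcs through the points of $\Gamma$. Section~\ref{sec:curves} shows that the arcs lie on one curve, which proves Theorem~\ref{thm:C}. Theorems~\ref{thm:A} and~\ref{thm:B} are proved in Section~\ref{sec:integers}.

\section{Generic coefficients and products of subspaces}\label{sec:kneser}

We begin with a lower bound for the dimension of a product.

\begin{lemma}\label{lem:kneser}
Let $\Omega$ be an algebraically closed field of characteristic two and let $\cA$ be a finite product of extension fields of $\Omega$. Let $E,E'\subseteq\cA$ be finite-dimensional $\Omega$-subspaces, each containing a unit. Then the stabilizer $H=\{h\in\cA:hEE'\subseteq EE'\}$ has a basis of orthogonal idempotents $e_1,\ldots,e_r$, and
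\[
 \dim EE'\geq\sum_{j=1}^r(\dim e_jE+\dim e_jE'-1).
\]
\end{lemma}
\begin{proof}
Since $EE'$ contains a unit, $H$ is a finite-dimensional reduced $\Omega$-algebra. This gives the idempotents, and $EE'=\bigoplus_j(e_jE)(e_jE')$. We may therefore assume that $H=\Omega$.

Choose bases $(a_i)$ of $E$ and $(a'_j)$ of $E'$. Take indeterminates $s_i,s'_j$ and set $\Lambda=\Omega(s_i,s'_j)$, $u=\sum s_ia_i$, and $u'=\sum s'_ja'_j$. After adjoining the indeterminates to each factor of $\cA$, the elements $u$ and $u'$ are units. It suffices to show that the map
\[
 E_\Lambda\oplus E'_\Lambda\longrightarrow(EE')_\Lambda,\qquad(y,y')\longmapsto yu'+uy',
\]
has kernel $\Lambda(u,u')$.

Take $(y,y')$ in the kernel and set $f=y/u=y'/u'$. Then
\[
 uu'f^2=yy'\in(EE')_\Lambda.
\]
The derivations $\partial/\partial s_i$ and $\partial/\partial s'_j$ preserve $(EE')_\Lambda$ and annihilate $f^2$. Applying both gives $a_ia'_jf^2\in(EE')_\Lambda$ for all $i,j$. Hence $f^2\in H\otimes_\Omega\Lambda=\Lambda$. All partial derivatives of $f^2$ vanish, so $f^2=c^2$ for some $c\in\Lambda$. Since the algebra is reduced, $f=c$.
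\end{proof}

\begin{remark}\label{rem:known}
The differentiation above is that of \cite[Lemma~3.3]{HM26}. The inequality itself is not new. It holds in every characteristic by the linear versions of Kneser's theorem in \cite{HLX02,MZ15,BL17}, which are proved by other means.
\end{remark}

From here until the end of Section~\ref{sec:curves}, we assume the hypotheses of Theorem~\ref{thm:C}. Replacing $F$ by its perfect closure, we may assume that $F$ is perfect. Set $G=\Gal(\Omega/F)$. We identify $K\otimes_F\Omega$ with the algebra $\Omega^\Gamma$ of functions on $\Gamma$, and we write $V$ also for $V\otimes_F\Omega$. The group $G$ acts semilinearly on $\Omega^\Gamma$ and preserves products and dimensions. A subspace is \emph{rational} if it is defined over $F$, or equivalently if it is stable under $G$. The words \emph{by symmetry} will refer to this action, which is $(d-2)$-transitive on $\Gamma$.

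Orthogonal complements in $\Omega^\Gamma$ are taken for the pairing $\sum_{x\in\Gamma}a(x)a'(x)$. Set
\[
 W_0=(V^2)^\perp .
\]
This is the component of degree $-2$ of the canonical module of the homogeneous coordinate ring of $\Gamma$. For a nonzero subspace $W\subseteq W_0$, set
\[
 \gamma(W)=\dim VW-\dim W-n+1 .
\]

\begin{lemma}\label{lem:basic}
The following assertions hold.
\begin{enumerate}
\item If $E$ is rational of dimension $r$, then restriction from $E$ to any $r$ points of $\Gamma$ is bijective. Hence every nonzero element of $E^\perp$ has more than $r$ nonzero values.
\item We have $VW_0\subseteq V^\perp$, and $vw\neq0$ for all nonzero $v\in V$ and $w\in W_0$.
\item We have $\gamma(W)\geq0$ for every nonzero subspace $W\subseteq W_0$.
\end{enumerate}
\end{lemma}
\begin{proof}
Restriction to some $r$ points is bijective, so (1) follows by symmetry. The inclusion in (2) is the definition of $W_0$. By (1), the function $v$ has fewer than $n$ zeros, while $w$ has more than $\dim V^2\geq n$ nonzero values. This proves (2).

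For (3), apply Lemma~\ref{lem:kneser} in the algebra of functions on the support of $W$. Each $e_jVW$ is a nonzero subspace of $V^\perp$. Thus $e_j$ is supported on more than $n$ points and $\dim e_jV=n$. Since $\sum_j\dim e_jW\geq\dim W$, we get $\dim VW\geq n+\dim W-1$.
\end{proof}

\section{Minimal subspaces of the canonical module}\label{sec:partners}

Here we replace $W_0$ by a subspace $W$ for which $VW$ loses few dimensions when $W$ is made smaller. Call a nonzero subspace $W\subseteq W_0$ \emph{admissible} if
\[
 \gamma(W)\leq\min\{g,\ \dim W-2\}.
\]
The space $W_0$ is admissible. Indeed, $\dim W_0=d-\dim V^2\geq g+2$, and $\dim VW_0\leq d-n$ gives $\gamma(W_0)\leq\dim V^2-2n+1\leq g$. By Lemma~\ref{lem:basic}\,(3), admissible subspaces have dimension at least two. Dimension two is the classical case.

\begin{lemma}\label{lem:pencil}
If some admissible subspace has dimension two, then $\Gamma$ lies on a rational normal curve.
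\end{lemma}
\begin{proof}
Let $w_1,w_2$ be a basis of such a subspace. Then $\dim(w_1V+w_2V)=n+1$. Hence there are $n-1$ independent relations $a_jw_1+b_jw_2=0$ with $a_j,b_j\in V$. By Lemma~\ref{lem:basic}\,(2), the matrix with columns $(a_j,b_j)$ is $1$-generic, that is, no invertible row and column operations produce a zero entry. The $2\times2$ minors of a $1$-generic $2\times(n-1)$ matrix of linear forms in $n$ variables define a rational normal curve \cite[Chapter~6]{E05}. These minors vanish on the support of $w_1$, which has more than $\dim V^2$ points. By Lemma~\ref{lem:basic}\,(1), they vanish on $\Gamma$.
\end{proof}

In the rest of this section and in Section~\ref{sec:arcs}, we assume that every admissible subspace has dimension at least three. We fix a rational admissible subspace $W$ of least dimension and write $\gamma=\gamma(W)$.

We shall need a bound for subspaces of $W$ that are not rational. We obtain it by intersecting conjugates, in the spirit of Hamidoune's isoperimetric method \cite{H96}.

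\begin{lemma}\label{lem:minimal}
Let $W'\subseteq W$ be any nonzero subspace of codimension $\rho\geq2$. Then
\[
 \min\{\dim(VW/VW'),\ \gamma+1\}\leq3(\rho-1).
\]
\end{lemma}
\begin{proof}
Suppose that $\dim(VW/VW')\geq3\rho-2$. Set $\kappa=3-2/\rho\geq2$. For a subspace $Y\subseteq W$, set
\[
 \Phi(Y)=\dim(VW/VY)-\kappa\codim Y,
\]
where codimension is taken in $W$. Then $\Phi(W)=0$ and $\Phi(W')\geq0$. Since $V(Y\cap Y')\subseteq VY\cap VY'$, we have
\begin{equation}\label{eq:supermodular}
 \Phi(Y\cap Y')+\Phi(Y+Y')\geq\Phi(Y)+\Phi(Y').
\end{equation}

Choose $E$ maximal among the proper subspaces of $W$ that contain $W'$ and satisfy $\Phi(E)\geq0$. Then $\Phi(Y)\leq\Phi(E)$ whenever $E\subseteq Y\subseteq W$. Every conjugate $\sigma E$, with $\sigma\in G$, has the same property. Thus \eqref{eq:supermodular} gives $\Phi(Y\cap\sigma E)\geq\Phi(Y)$ for every $Y$. It follows that every intersection $Y$ of conjugates of $E$ has $\Phi(Y)\geq0$. If $Y\neq0$, this reads
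\begin{equation}\label{eq:drop}
 \gamma(Y)\leq\gamma-(\kappa-1)\codim Y.
\end{equation}
Since $\kappa\geq2$, every such $Y$ is admissible.

The intersection of all conjugates of $E$ is rational and proper, so it is zero by the choice of $W$. Intersect the conjugates one at a time and let $Y$ be the last nonzero space obtained. Then $3\leq\dim Y\leq\codim E\leq\rho$, and so $\codim Y\geq\gamma+2-\rho$. Lemma~\ref{lem:basic}\,(3) and \eqref{eq:drop} give
\[
 \rho\gamma\geq(2\rho-2)(\gamma+2-\rho),
\]
or equivalently $(\rho-2)\gamma\leq(\rho-2)(2\rho-2)$. As $\rho\geq3$, we obtain $\gamma+1\leq2\rho-1\leq3(\rho-1)$.
\end{proof}

\section{The duality pairing and formal arcs}\label{sec:arcs}

In this section we lift the multiplication $V\times W\to VW$ from $\Gamma$ to formal arcs through its points.

Choose distinct points $x_1,\ldots,x_n\in\Gamma$. Let $v_1,\ldots,v_n$ be the dual basis of $V$, so that $v_i(x_i)=1$ and $v_i(x_j)=0$ for $j\neq i$. Set
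\[
 V_i=\langle v_1,\ldots,v_i\rangle,\qquad Z_i=\{x_{i+1},\ldots,x_n\}.
\]
By Lemma~\ref{lem:basic}\,(1), for $i\geq1$ the set $Z_i$ is the common zero set of $V_i$ in $\Gamma$. A \emph{relation of length $i$} is a tuple $(w_1,\ldots,w_i)\in W^i$ with $\sum_lv_lw_l=0$. For $i\geq2$, let $W_i\subseteq W$ be the space of last entries of these relations. For $i\geq2$ and $j\geq1$, set
\[
\begin{aligned}
 \delta_i&=\codim W_i=\dim(V_iW/V_{i-1}W),\\
 \varepsilon_j&=\dim(VW/V_jW)-(n-j)=\sum_{l>j}(\delta_l-1).
\end{aligned}
\]
By symmetry, these numbers do not depend on the chosen points. We have $\varepsilon_1=\gamma$, since $\dim v_1W=\dim W$. Let $s\geq1$ be the least index with $\varepsilon_s=0$.

\begin{lemma}\label{lem:levels}
We have $s\leq\gamma+1$. Moreover, $\delta_i\geq2$ for $2\leq i\leq s$, and $\delta_i=1$ for $i>s$. If $2\leq i\leq s$ and $z\in Z_i$, then some relation of length $i$ has $w_i(z)\neq0$.
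\end{lemma}
\begin{proof}
The space $V_{i-1}W$ vanishes at $x_i$ and $v_iW$ does not, so $\delta_i\geq1$. By symmetry,
\[
 \delta_{i+1}\leq\dim\bigl((V_{i-1}W+v_{i+1}W)/V_{i-1}W\bigr)=\delta_i .
\]
Together with $\sum_{i\geq2}(\delta_i-1)=\gamma$, this gives the first two assertions and $\delta_i\leq\gamma+1$.

Let $2\leq i\leq s$. Both $\dim W$ and $|Z_i|\geq n-\gamma-1$ are at least $\gamma+2$. By Lemma~\ref{lem:basic}\,(1), the elements of $W$ vanishing on $Z_i$ form a subspace of codimension at least $\gamma+2$. Hence $W_i$ does not vanish on all of $Z_i$. By symmetry, it vanishes at no point of $Z_i$.
\end{proof}

For $m\geq1$, set $\cO=K[t]/(t^m)\otimes_F\Omega=\prod_{x\in\Gamma}\cO_x$, where $\cO_x=\Omega[t]/(t^m)$. An \emph{$m$-jet} is a pair of linear maps $V\to\cO$ and $W\to\cO$, defined over $F$, with the following properties:
\begin{enumerate}
\item[(a)] modulo $t$, they are the inclusions into $\Omega^\Gamma$;
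\item[(b)] every relation $\sum_{l=1}^nv_lw_l=0$ remains true in $\cO$;
\item[(c)] if $m\geq2$, then for each $x\in\Gamma$ some element of $V$ generates $t\cO_x$.
\end{enumerate}
The inclusions form the unique $1$-jet.

Fix an $m$-jet, and use it to regard $V$, $W$, and $VW$ as subspaces of $\cO$. We have
\begin{equation}\label{eq:transversal}
 v_i\cO_{x_j}=t\cO_{x_j}\qquad\text{for all }i\neq j.
\end{equation}
This is trivial for $m=1$. For $m\geq2$ and fixed $j$, it holds for some $i$ by (c), and then for all $i\neq j$ by symmetry.

Let $\omega=\Hom_\Omega(\cO,\Omega)=\prod_x\omega_x$ be the canonical module of $\cO$. Each $\omega_x$ is free of rank one over $\cO_x$, and its socle is spanned by the evaluation $\ev_x$. Set
\[
\begin{aligned}
 U&=\{u\in\omega:u(VW)=0\},\\
 U_i&=\{(u_1,\ldots,u_i)\in U^i:v_lu_j=v_ju_l\text{ for all }j,l\leq i\}.
\end{aligned}
\]
Thus $U_1=U$. We use these spaces to show that, near a point of $Z_i$, the relations of length $i$ can be divided by $v_1$. For $1\leq i<n$, consider the following condition.

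\smallskip
\noindent$(\ast_i)$\quad For every $z\in Z_i$ there are $\varphi_1=1,\varphi_2,\ldots,\varphi_i\in\cO_z$ such that, in $\cO_z$, we have $v_l=\varphi_lv_1$ for all $l\leq i$ and $\sum_l\varphi_lw_l=0$ for every relation of length $i$.
\smallskip

By symmetry, it suffices to check $(\ast_i)$ at one point of $Z_i$. The condition $(\ast_1)$ holds because the only relation of length one is zero.

\begin{lemma}\label{lem:pairing}
Let $1\leq i<n$.
\begin{enumerate}
\item If $i\leq s$ and $(\ast_i)$ holds, then the $\varphi_l$ are unique. Moreover, every $(u_1,\ldots,u_i)\in U_i$ satisfies $u_l=\varphi_lu_1$ in $\omega_z$ for each $z\in Z_i$.
\item If $\dim U-\dim U_i\leq n-2$, then $(\ast_i)$ holds.
\end{enumerate}
\end{lemma}
\begin{proof}
By \eqref{eq:transversal}, an element $\xi\in\omega$ with $v_1\xi=0$ is a linear combination of the $\ev_z$ with $z\in Z_1$. These evaluations are independent on $V$ and on $VW$. Hence $\xi=0$ if $\xi$ also annihilates one of these two spaces. In particular, an element of $U_i$ is determined by its first entry.

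Take $(u_1,\ldots,u_i)\in U_i$ and a relation of length $i$. The element $\xi=\sum_lw_lu_l$ annihilates $V$, and $v_1\xi=(\sum_lv_lw_l)u_1=0$. Therefore
\begin{equation}\label{eq:dual-relation}
 \sum_{l\leq i}w_lu_l=0.
\end{equation}

For (1), Lemma~\ref{lem:levels} gives, for each $2\leq l\leq i$, a relation of length $l$ whose last entry is a unit of $\cO_z$. These relations determine the $\varphi_l$ successively. Comparing with \eqref{eq:dual-relation} gives $u_l=\varphi_lu_1$ by induction on $l$.

For (2), we first show that $U\to\bigoplus_{z\in Z_1}\omega_z/t\omega_z$ is surjective. Otherwise, by duality, $VW$ would contain a nonzero element of $\bigoplus_{z\in Z_1}t^{m-1}\cO_z$. For $m\geq2$ this is impossible, since reduction modulo $t$ is injective on $VW$ by (b). For $m=1$ it is impossible because $VW\subseteq V^\perp$ and $|Z_1|<n$.

The target of this surjection has dimension $n-1$. Hence there are $(u_1,\ldots,u_i)\in U_i$ and $z\in Z_1$ such that $u_1$ generates $\omega_z$. For $2\leq l\leq i$, the equation $v_lu_1=v_1u_l$ shows that $z\neq x_l$. Thus $z\in Z_i$. Define $\varphi_l\in\cO_z$ by $u_l=\varphi_lu_1$. The equations $v_lu_1=v_1u_l$ and \eqref{eq:dual-relation} give $(\ast_i)$ at $z$.
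\end{proof}

The next lemma bounds the loss of dimension from $U_{i-1}$ to $U_i$ in two ways. The second bound is modelled on the inductive step in Petridis' proof of Pl\"unnecke's inequality \cite{Pe12}.

\begin{lemma}\label{lem:step}
Let $2\leq i\leq s+1$ and suppose that $(\ast_{i-1})$ holds. Then
\[
 \dim U_{i-1}-\dim U_i\leq\varepsilon_{i-1}+1.
\]
If $(\ast_i)$ also holds, then $\dim U_{i-1}-\dim U_i\leq\dim(VW/VW_i)$.
\end{lemma}
\begin{proof}
Let $T$ be the space of tuples $(u_1,\ldots,u_i)\in U_{i-1}\times\omega$ such that
\begin{equation}\label{eq:extend}
 v_lu_i=v_iu_l\qquad\text{for every }l<i.
\end{equation}
Then $U_i$ is the subspace of $T$ on which $u_i(VW)=0$.

Given an element of $U_{i-1}$, we solve \eqref{eq:extend} for $u_i$ one point at a time. Outside $Z_{i-1}$, some $v_l$ with $l<i$ is a unit, and $u_i=v_iu_l/v_l$ is the unique solution. At $z\in Z_{i-1}$, Lemma~\ref{lem:pairing}\,(1) reduces \eqref{eq:extend} to the single equation $v_1u_i=v_iu_1$. By \eqref{eq:transversal}, it is always solvable if $z\in Z_i$. At $z=x_i$ it is solvable precisely when $u_1\in t\omega_z$, which is at most one linear condition. In both cases we may add any multiple of $\ev_z$ to a solution. Hence
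\[
 \dim T\geq\dim U_{i-1}-1+|Z_{i-1}|=\dim U_{i-1}+n-i.
\]
For a tuple in $T$, we have $u_i(v_lw)=u_l(v_iw)=0$ for all $l<i$ and $w\in W$. Thus $U_i$ has codimension at most $\dim(VW/V_{i-1}W)=\varepsilon_{i-1}+n-i+1$ in $T$. This proves the first bound.

Suppose that $(\ast_i)$ holds. Let $T'\subseteq T$ consist of the tuples with $u_i=\varphi_iu_1$ at every $z\in Z_i$. This prescribes one solution at each point of $Z_i$ and leaves the choice at $x_i$ free. Hence $\dim T'\geq\dim U_{i-1}$.

Take a tuple in $T'$ and a relation of length $i$. We claim that $\sum_lw_lu_l=0$. At a point of $Z_i$, this follows from $u_l=\varphi_lu_1$ and $(\ast_i)$. At any other point some $v_j$ with $j\leq i$ is a unit, and $v_j\sum_lw_lu_l=(\sum_lv_lw_l)u_j=0$. This proves the claim. Consequently
\[
 u_i(vw_i)=-\sum_{l<i}u_l(vw_l)=0\qquad\text{for every }v\in V.
\]
Thus $u_i$ annihilates $VW_i$, and $U_i\cap T'$ has codimension at most $\dim(VW/VW_i)$ in $T'$.
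\end{proof}

We can now extend the jet. The hypothesis $n\geq3g+3$ is used in full only here.

\begin{proposition}\label{prop:arcs}
Every $m$-jet lifts to an $(m+1)$-jet.
\end{proposition}
\begin{proof}
We first prove $(\ast_i)$ for $i\leq s+1$ by induction. Let $2\leq i\leq s+1$ and assume $(\ast_l)$ for all $l<i$. For $2\leq l<i$, the space $W_l$ is nonzero and $\delta_l\geq2$ by Lemma~\ref{lem:levels}. Lemmas~\ref{lem:step} and~\ref{lem:minimal} give
\[
 \dim U_{l-1}-\dim U_l\leq\min\{\dim(VW/VW_l),\ \gamma+1\}\leq3(\delta_l-1).
\]
Using the first bound of Lemma~\ref{lem:step} for the last step, we obtain
\[
 \dim U-\dim U_i\leq3\sum_{l=2}^{i-1}(\delta_l-1)+\varepsilon_{i-1}+1\leq3\gamma+1\leq n-2.
\]
So $(\ast_i)$ holds by Lemma~\ref{lem:pairing}\,(2).

Next we prove $(\ast_{n-1})$. Set $z=x_n$. For each $j$ with $s<j<n$, apply $(\ast_{s+1})$ at $z$ after interchanging $x_j$ and $x_{s+1}$. This gives an element $\varphi_j\in\cO_z$ with $v_j=\varphi_jv_1$. The accompanying elements $\varphi_1,\ldots,\varphi_s$ do not depend on $j$, by Lemma~\ref{lem:pairing}\,(1). Since $\varepsilon_s=0$, the space $V_sW$ consists of all elements of $VW$ that vanish on $Z_s$.

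Let $(w_1,\ldots,w_{n-1})$ be a relation. For $s<j<n$, evaluation at $x_j$ gives $w_j(x_j)=0$, so $v_jw_j\in V_sW$. The relation is therefore a sum of relations, each involving only $v_1,\ldots,v_s$ and one further $v_j$. Hence
\begin{equation}\label{eq:divided}
 \sum_{l<n}\varphi_lw_l=0\quad\text{in }\cO_z .
\end{equation}

We now lift the jet at $z$ to $\Omega[t]/(t^{m+1})$. Choose a lift $\hat v_1$ of $v_1$ that generates $(t)$. Set $\hat v_l=\varphi_l\hat v_1$ for $l<n$, which is well defined modulo $t^{m+1}$. Choose any lift $\hat v_n$ of $v_n$ and any linear lift $w\mapsto\hat w$ of $W$. For every relation of length $n$, the sum $\sum_l\hat v_l\hat w_l$ is a multiple of $t^m$. By \eqref{eq:divided}, it vanishes if $w_n=0$. It therefore equals $\lambda(w_n)t^m$ for some linear form $\lambda$ on $W$. After replacing $\hat w$ by $\hat w-\lambda(w)t^m$, all relations hold.

Finally, the conditions (b) on the coefficients of $t^m$ in a lift form a system of linear equations over $K$. We have solved this system after the field extension $z\colon K\to\Omega$, so it has a solution over $K$. For $m\geq2$, condition (c) is inherited. For $m=1$, it says that the solution avoids a certain linear subspace defined over $K$. Our solution over $\Omega$ does so, and hence so does some solution over $K$.
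\end{proof}

\section{A curve of small degree}\label{sec:curves}

It remains to pass from the formal arcs to an algebraic curve. For this we apply Lemma~\ref{lem:kneser} to a generic hyperplane section of their closure.

\begin{proof}[Proof of Theorem~\ref{thm:C}]
Since $d>2(n-1+g)$, the assertion on quadrics follows from the first assertion and B\'ezout's theorem. By Lemma~\ref{lem:pencil}, we may assume that no admissible subspace has dimension two. Choose $W$ as in Section~\ref{sec:partners}.

Proposition~\ref{prop:arcs} gives maps from $V$ and $W$ to $\prod_{x\in\Gamma}\Omega[[t]]$ that preserve all relations. They define an immersed formal arc in $\PP^{n-1}$ through each $x\in\Gamma$. Let $X_x$ be its Zariski closure and set $X=\bigcup_xX_x$. The $X_x$ are irreducible of positive dimension and are permuted by $G$. By symmetry, they are either all equal or pairwise distinct.

For $q\in\PP^{n-1}$, let $V(-q)\subseteq V$ be the space of forms vanishing at $q$. A linear form on $VW/V(-q)W$ has the shape $vw\mapsto v(q)\mu(w)$ with $\mu\in W^*$. This quotient is nonzero along the arcs, and hence on $X$ by semicontinuity. At the points of $\Gamma$ it has dimension $\delta_n=1$. On an open neighbourhood $X^\circ$ of $\Gamma$ in $X$, we therefore obtain a morphism $q\mapsto[\mu_q]$ to the projective space of lines in $W^*$. It sends $x\in\Gamma$ to $[\ev_x]$.

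Let $v\in V$ be a linear form with indeterminate coefficients, and extend scalars to an algebraically closed field containing them. Set $D_x=X_x\cap\{v=0\}$ and $D=\bigcup_xD_x$. Let $\cA$ be the product of the function fields of the irreducible components of $D$. After dividing by general elements of $V$ and $W$, evaluation at $q$ and at $\mu_q$ maps $V$ and $W$ onto subspaces $E,E'\subseteq\cA$ containing $1$. The product $EE'$ is a quotient of $VW/vW$. Hence
\begin{equation}\label{eq:section}
 \dim EE'\leq n-1+\gamma .
\end{equation}

The idempotents of Lemma~\ref{lem:kneser} partition the components of $D$ into classes. Call a class \emph{full} if it is a union of some of the $D_x$. If $\dim X\geq2$, each $D_x$ is irreducible by Bertini's theorem, so every class is full. Suppose that $\dim X=1$. For any $x,y\in\Gamma$, the triples consisting of distinct points $q\in X_x$ and $q'\in X_y$ and a hyperplane through both form an irreducible variety. Thus monodromy is transitive on the pairs of distinct points in $D_x\times D_y$. It also preserves the partition. Hence every class is either full or a single point.

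Let $S\subseteq\Gamma$ have $n-1$ elements. By \eqref{eq:transversal}, the hyperplane spanned by $S$ is transversal to the arc at each $x\in S$. Its universal formal deformation is a generic hyperplane. By Hensel's lemma, this deformation meets the arc at $x$ in a point specializing to $x$. It follows that there are linearly independent points $q_x\in D_x\cap X^\circ$, for $x\in S$, such that the $\mu_{q_x}$ span a space of dimension at least $\min\{n-1,\dim W\}\geq\gamma+2$.

Consider a full class with idempotent $e$, and let $N$ be the number of points $x\in\Gamma$ for which it contains $D_x$. If $N\geq n-1$, the preceding paragraph gives
\[
 \dim eE+\dim eE'-1\geq(n-1)+(\gamma+2)-1=n+\gamma.
\]
This contradicts Lemma~\ref{lem:kneser} and \eqref{eq:section}. So $N<n-1$, and the class contributes at least $N$ to the sum in Lemma~\ref{lem:kneser}. Every class that is not full contributes one.

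If the $X_x$ were pairwise distinct, the sum would thus be at least $d$, contrary to \eqref{eq:section}. Hence $X$ is irreducible. A full class would now have $N=d$, so there is none. Therefore $X$ is a curve and every class is a single point. We conclude that $\deg X=|D|\leq n-1+\gamma\leq n-1+g$.
\end{proof}

\section{Monomial curves and sets of integers}\label{sec:integers}

We now return to a set $A$ of $k$ integers. After an affine transformation, we may assume that $\min A=0$ and $\gcd A=1$. Set $\ell=\max A$. The shortest arithmetic progression containing $A$ then has $\ell+1$ terms. Let $C\subseteq\PP^{k-1}$ be the closure of the curve $t\mapsto(t^a)_{a\in A}$ over $\overline{\mathbb F}_2$. It is nondegenerate of degree $\ell$. With indeterminates $c_a$, set
\[
 F=\overline{\mathbb F}_2(c_a:a\in A),\qquad\theta=\sum_{a\in A}c_at^a,\qquad K=F[t]/(\theta).
\]
The polynomial $\theta$ is irreducible and separable. Its roots correspond to the points of the generic hyperplane section of $C$.

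\begin{lemma}\label{lem:monodromy}
If $k\geq7$ and $A$ has at least two even and at least two odd elements, then $K/F$ is symmetric.
\end{lemma}
\begin{proof}
A curve is \emph{strange} if its tangent lines at smooth points all pass through one point. For $C$ such a point would be unique. It would thus be fixed by the torus acting on $C$, and so be a coordinate point. The tangent line at $t=1$ consists of the vectors that are constant on the even elements and on the odd elements of $A$. It contains no coordinate point, so $C$ is not strange.

By \cite[Lemma~1.1]{R87}, the general hyperplane section of a nondegenerate integral curve that is not strange is in linearly general position. The linearly independent $(k-1)$-tuples of points of $C$ form an irreducible variety. Hence the Galois group of $\theta$ is $(k-1)$-transitive on the roots. Every finite $6$-transitive group contains the alternating group \cite{C81}.
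\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
We must show that $\ell\leq2k-2+2b$.

Suppose first that some $x\in A$ is alone in its parity class, and set $A'=A\setminus\{x\}$. If $2x\notin2A'$, the indicator function of $x$ is a Freiman homomorphism, contrary to $\dim A=1$. Thus $x$ is the midpoint of two elements of $A'$. It follows that $0,\ell\in A'$ and $\gcd A'=2$. The sets $2A'$ and $x+A'$ are disjoint, so
\[
 |2A'|\leq2k-2+b\leq3(k-1)-4.
\]
By the $3k-4$ theorem, $A'$ lies in a progression with at most $k+b$ terms. Hence $\ell\leq2(k+b-1)$.

In the remaining case $K/F$ is symmetric by Lemma~\ref{lem:monodromy}. Suppose that $\ell\geq2k-1+2b$. Let $V\subseteq K$ be the span of the $t^a$ with $a\in A$, and set $n=\dim V=k-1$. The span of the monomials with exponents in $2A$ contains the $k$ independent polynomials $t^a\theta$, where $a\in A$. Therefore
\[
 \dim V^2\leq|2A|-k=2n-1+b,\qquad\ell\geq2n+2b+1,\qquad n\geq3b+3.
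\]
Theorem~\ref{thm:C} applies with $g=b$. It gives an irreducible curve $X$ in the hyperplane $\sum c_ay_a=0$ of $\PP^{k-1}_\Omega$, where the $y_a$ are the coordinates. This curve contains the hyperplane section $\Gamma$ of $C$ and lies on every quadric through $\Gamma$. In particular, it satisfies the equations
\[
 y_{a_1}y_{a_2}=y_{a_3}y_{a_4}\qquad\text{whenever }a_1+a_2=a_3+a_4 .
\]
In the open torus of $\PP^{k-1}$, these equations define a subgroup of dimension $\dim A=1$. Its identity component is therefore the part of $C$ in the torus. Since $X$ is irreducible and meets this component in $\Gamma$, we obtain $X=C$. This is impossible because $C$ lies in no hyperplane.
\end{proof}

\begin{remark}
The last step of Lemma~\ref{lem:monodromy} rests on the classification of finite simple groups, but this dependence can be removed. The proof of Theorem~\ref{thm:C} uses characteristic two only in Lemma~\ref{lem:kneser}. By Remark~\ref{rem:known}, the theorem therefore holds in characteristic zero as well. There the Galois group of a generic hyperplane section of an integral curve is the full symmetric group \cite{EH82}.
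\end{remark}

\begin{example}\label{ex:sharp}
For $0\leq b\leq k-5$, set
\[
 A=\{0,2,4,\ldots,2(k-3)\}\cup\{1,\ 2(k-1+b)\}.
\]
This set has $k$ elements and dimension one. Its sumset has $2k-2+b$ even elements and $k-1$ odd elements. Thus $|2A|=3k-3+b$, while $\ell+1=2k-1+2b$. So the bound in Theorem~\ref{thm:B} is attained.
\end{example}

For sets of higher dimension we use two results of Freiman \cite[Lemma~1.14 and Theorem~1.17]{F73}; see also \cite[Section~2]{CSS20}. First, a set of dimension $r$ satisfies $|2A|\geq(r+1)k-\binom{r+1}{2}$. Second, if $\dim A=2$, $k\geq11$, and $|2A|<10k/3-5$, then $A$ is Freiman isomorphic to a subset of
\[
 \{(0,j):0\leq j<k_1\}\cup\{(1,j):0\leq j<k_2\}\subseteq\ZZ^2
\]
for some $k_1,k_2$ with $k_1+k_2\leq|2A|-2k+3$.

\begin{proof}[Proof of Theorem~\ref{thm:A}]
If $\dim A=1$, apply Theorem~\ref{thm:B}. Since $|2A|<10k/3-5<4k-6$, the only other possibility is $\dim A=2$.

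Let $A^*\subseteq\ZZ^2$ be the isomorphic copy of $A$ given above, so that $k_1+k_2\leq k+b$. It meets both lines, since otherwise $|2A|\leq2(k+b)-1<3k-3+b$. As $\dim A=2$, the isomorphism $A^*\to A$ is the restriction of an affine map $\QQ^2\to\QQ$. Take the images of the two segments and discard the terms that are not integers. We obtain progressions $P_1,P_2\subseteq\ZZ$ with a common difference $q\geq1$ such that $A\subseteq P_1\cup P_2$ and $|P_1|+|P_2|\leq k+b$.

If $2P_1$, $P_1+P_2$, and $2P_2$ are pairwise disjoint, we are done. Otherwise set $l_i=|P_i|-1$ and recall that $\gcd A=1$. If $2P_1$ meets $2P_2$, then $q\leq2$ and the convex hulls of $P_1$ and $P_2$ intersect. If $2P_i$ meets $P_1+P_2$, then $q=1$ and the distance between $P_1$ and $P_2$ is at most $l_i$. In both cases
\[
 \ell\leq2(l_1+l_2)\leq2(k+b-2),
\]
so $A$ lies in an arithmetic progression with fewer than $2k-1+2b$ terms.
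\end{proof}

\begin{example}\label{ex:ten}
Let $N$ be large and set $A=\{i+Nj:i,j\geq0,\ i+j\leq3\}$. Then $k=10$ and $|2A|=28$, so $b=1<k/3-2$. The set lies in no progression with $21$ terms. If it lay in a bi-arithmetic progression with at most $11$ terms, some positive difference would occur at least seven times in $A$. But each positive difference occurs at most six times. Thus the hypothesis $k\geq11$ in Theorem~\ref{thm:A} cannot be replaced by $k\geq10$.
\end{example}

\end{document}
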